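# Stability of the Borell–Brascamp–Lieb inequality with optimal dependence on the deficit and the weight

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that three integrable functions satisfy the Borell–Brascamp–Lieb inequality with exponent $p>-1/n$, weight $\lambda\le 1/2$ and deficit $\delta$. We prove that, up to translations, they lie within $C_{n,p}\sqrt{\delta/\lambda}$ of one $p$-concave function. Figalli, van Hintum and Tiba predicted this bound. It was known only when one input is already $p$-concave, even in the Prékopa–Leindler case. We also prove that the input of weight $\lambda$ lies within $C_{n,p}\,\delta/\lambda$ of a $p$-concave function. Both bounds are optimal in $\delta$ and $\lambda$.

## 1. Introduction

For $0<\lambda<1$ and $a,b>0$, let $M_p(a,b)=((1-\lambda)a^p+\lambda b^p)^{1/p}$ and $M_0(a,b)=a^{1-\lambda}b^\lambda$. Set $M_p(a,b)=0$ if $ab=0$. We consider nonnegative integrable functions on $\mathbb R^n$ with
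$$h((1-\lambda)x+\lambda y)\ge M_p(f(x),g(y))\quad\text{for all }x,y,\qquad \int f=\int g=1,\qquad \int h\le 1+\delta. \tag{1.1}$$
General masses reduce to unit masses by a rescaling that may change $\lambda$; see [ILS, Appendix A].

The Borell–Brascamp–Lieb inequality [Bo, BL] states that $\int h\ge1$ if $p\ge-1/n$. Dubuc [Du] found the equality cases. Ishige, Liu and Salani [ILS] proved the inequality by diffusion equations, recovered the equality case for $p=0$ and continuous compactly supported functions, and pointed to stability as an open question.

### Best previous results

Let $\lambda\le1/2$ and $p>-1/n$.

* After non-sharp estimates such as [BFR], Figalli, van Hintum and Tiba [FHT3, Theorem 1.6] proved that $f$ and $g$ are, up to translation, within $C_{n,p,\lambda}\sqrt\delta$ of a $p$-concave function in $L^1$. When $f=g$ they obtained $C_{n,p,\lambda}\delta$.
* In the October 2026 version of [FHT3] they state that the bound should be $C_{n,p}\sqrt{\delta/\lambda}$. They prove this when one input is $p$-concave (Theorem 1.9 and Remark 1.10).
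* Machado and Ramos [MR] gave a simpler proof for $p=0$. They obtain $e^{Cn}\sqrt{\delta/\lambda}$ when one input is log-concave. For general inputs their dependence on $\lambda$ is not optimal.
* For sets, the bound $C_d\sqrt{\delta/\lambda}$ is known when one set is convex [BJ], or when $\delta$ is below a threshold depending on $\lambda$ [FHT1]; see also [FHT2]. The linear bound $C_{d,\lambda}\delta$ for the distance to the convex hull is proved in [FHT1]. The bound $C_d\delta/\lambda$ for two equal sets is proved in [HST].

### New results

**Theorem 1.** *Let $n\ge1$, $-1/n<p<\infty$ and $\bar\lambda<1$. There is $C=C(n,p,\bar\lambda)$ with the following property. If (1.1) holds with $0<\lambda\le\bar\lambda$ and $0<\delta\le1$, then there are a $p$-concave function $\ell$ and $v\in\mathbb R^n$ such that*
$$\|g-\ell\|_1\le C\,\frac\delta\lambda,\qquad \|f(\cdot+v)-\ell\|_1+\|h(\cdot+(1-\lambda)v)-\ell\|_1\le C\sqrt{\frac\delta\lambda}.$$

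Taking $\bar\lambda=1/2$ gives the bound predicted in [FHT3], with no concavity assumption. The linear estimate extends that of [FHT3] from $f=g$ to arbitrary pairs and makes its dependence on $\lambda$ optimal.

The main step is a theorem for sets that is uniform in $\lambda$. Here $|\cdot|$ is outer Lebesgue measure.

**Theorem 2.** *Let $d\ge2$ and $\bar\lambda<1$. There are $\varepsilon_0,C>0$, depending only on $d$ and $\bar\lambda$, with the following property. Let $A,B\subset\mathbb R^d$ be measurable, $|A|=|B|=1$, $0<\lambda\le\bar\lambda$, and $|(1-\lambda)A+\lambda B|\le1+\lambda\varepsilon$ with $\varepsilon\le\varepsilon_0$. Then*
$$\text{(a)}\quad |\operatorname{co}B\setminus B|\le C\varepsilon,\qquad\qquad \text{(b)}\quad \inf_v|A\triangle(B+v)|\le C\sqrt\varepsilon .$$

Part (a) is the first of the two inequalities in [FHT1, Conjecture 14.1].

**Optimality.** Let $n=1$ and $0<a\le1/2$. For $n>1$, multiply the examples by the indicator of a unit cube.

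* Take $f=1_{[0,1]}$, $g=(1+a)^{-1}1_{[0,1+a]}$ and $h=M_p(1,(1+a)^{-1})1_{[0,1+\lambda a]}$. The deficit is at most $C\lambda a^2$, while every translate of $f$ is at distance at least $a$ from $g$.
* Take $f=1_{[0,1]}$, $g=1_{[0,1/2]\cup[1/2+a,1+a]}$ and $h=1_{[0,1+\lambda a]}$. The deficit is $\lambda a$, while $g$ is at distance at least $a$ from every quasi-concave function.

Theorem 1 fails at $p=-1/n$ [FHT3]. Our constants come partly from compactness, and we make no claim about their growth in $n$ or $p$.

### Tools and credit

We use the Brunn–Minkowski and Borell–Brascamp–Lieb inequalities, John's theorem, and the following results.

* **(R1)** [FJ, Theorem 1.1]. Compact sets $X,Y\subset\mathbb R$ of positive length satisfy $|X+Y|\ge|X|+|Y|+\min\{|X|,|Y|,|\operatorname{co}X\setminus X|\}$.
* **(R2)** [FJ, Theorem 1.3]. Given $d,\tau,\eta$, there is $\delta_0>0$ such that the following holds. If $\lambda\in[\tau,1-\tau]$, $|A|=|B|=1$ and $|(1-\lambda)A+\lambda B|\le1+\delta_0$, then a convex set of volume at most $1+\eta$ contains $B$ and a translate of $A$.
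* **(R3)** [FMP]. Let $K$ be a convex body with support function $h_K$, and let $E$ be a bounded smooth open set with outer normal $\nu$. If $|\rho K|=|E|$, then
$$P_K(E):=\int_{\partial E}h_K(\nu)\ge d|K|^{1/d}|E|^{1-1/d}\Big(1+c_d\inf_v\frac{|E\triangle(v+\rho K)|^2}{|E|^2}\Big).$$
* **(R4)** [Kn]. Nonempty compact subsets of a torus of volume $V$ satisfy $|X+Y|\ge\min\{V,|X|+|Y|\}$.

Subdividing simplices at central points and partitioning into cones of equal mass are ideas from [FHT1]. That the convex hull governs the limit $\lambda\to0$ goes back to Ruzsa [Ru]. Matching levels by mass is used in [FHT3, MR], and applying set stability to overlapping slabs of the hypograph is the method of [MR].

## 2. Preliminaries

Constants $c,C>0$ depend only on the dimension, $p$ and $\bar\lambda$. They never depend on $\lambda$. We write $a\asymp b$ if $cb\le a\le Cb$, and $\mathbb B_\rho$ for the closed ball of radius $\rho$ about $0$. Put
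$$\psi(t)=\min\{1,\log^2t\},\qquad \Phi(z)=\log(1-\lambda+\lambda e^z),\qquad \sigma=\frac{\lambda}{1-\lambda}.$$
Then $|a-b|\le\max\{a,b\}\sqrt{\psi(a/b)}$. The function $\Phi$ is convex, $\Phi''\asymp\lambda$ on bounded intervals, and $\frac{d}{dx}\log M_q(1,e^x)=\Phi'(qx)$. Hence, for fixed $q>q'$,
$$\log\frac{M_q(a,b)}{M_{q'}(a,b)}\ge c\lambda\psi(a/b),\qquad\text{and}\qquad \log\frac{M_q(a,b)}{M_{q'}(a,b)}\le C\lambda\psi(a/b)\ \text{ if }a\asymp b. \tag{2.1}$$

For compact sets of equal volume define
$$\mathcal D(A,B)=\lambda^{-1}\big(|(1-\lambda)A+\lambda B|-|A|\big)\ge0.$$
It suffices to prove Theorem 2 for compact sets. Indeed, one can approximate from inside by compact sets of equal volume, retaining any prescribed finite subset of $B$.

In Sections 2–4, $A$ and $B$ are compact of volume $1$, $\varepsilon=\mathcal D(A,B)$, and $K=\operatorname{co}B$. We may translate $A$ and $B$ separately and apply a common volume-preserving linear map.

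**Lemma 2.1 (partitions).** *Let $U(y)=\max_j(a_j\cdot y+b_j)$, with finitely many distinct $a_j$. Let $B_j$ be the part of $B$ where the $j$-th term is maximal, and keep only the indices with $|B_j|>0$. There are compact $A_j\subset A$ with $|A_j|=|B_j|$ and $\sum_j\mathcal D(A_j,B_j)\le\mathcal D(A,B)$.*

*Proof.* As in [AHA], minimize $\int_A\max_j(a_j\cdot x+c_j)\,dx-\sum_j c_j|B_j|$ over $(c_j)$. This function is unchanged when a constant is added to all $c_j$, and it is coercive on $\{\max c_j=0\}$. At a minimizer, the part $A_j$ of $A$ where the $j$-th term is maximal has volume $|B_j|$.

On $(1-\lambda)A_j+\lambda B_j$, the $j$-th of the functions $a_i\cdot z+(1-\lambda)c_i+\lambda b_i$ is maximal. So these sets overlap in null sets. ∎

For the same reason, cutting $A$ and $B$ by parallel half-spaces into pieces of equal volume does not increase $\mathcal D$.

**Lemma 2.2 (uniform qualitative stability).** *As $\varepsilon\to0$, we have $|K\setminus B|+\inf_v|(A+v)\triangle K|\to0$, uniformly in $A$, $B$ and $\lambda\le\bar\lambda$.*

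*Proof.* By (R2), it suffices to consider a sequence with $\varepsilon\to0$ and $\lambda\to0$. Assume $0\in B$. We have
$$|A+\sigma B|\le1+(d+o(1))\sigma. \tag{2.2}$$
The function $N(v)=|A\triangle(A+v)|$ is even and subadditive. By (2.2), $N(\sigma y)\le C\sigma$ for $y\in B$. Since $\int|A\cap(A+v)|\,dv=1$, we also have $|\{N\le1\}|\le2$.

Choose $y_1,\dots,y_d\in B$ maximizing $V=|\det(y_1,\dots,y_d)|$. We may assume $y_i=V^{1/d}e_i$. Then $B\subset Q:=V^{1/d}[-1,1]^d$. So $V\ge2^{-d}$, and the image of $B$ in $\mathbb R^d/V^{1/d}\mathbb Z^d$ has volume at least $2^{-d}$.

By (R4), the image of the $m$-fold sum $B+\dots+B$ has volume at least $\min\{V,2^{-d}m\}$. A point of $mQ$ congruent to a point of this sum differs from it by at most $2dm$ vectors $\pm y_i$. Therefore $N(\sigma x)\le Cm\sigma$ on a subset of $mQ$ of volume at least $(2m)^d\min\{V,2^{-d}m\}$.

Taking $m=\lfloor c/\sigma\rfloor$ gives $\min\{V,2^{-d}m\}\le C$, so eventually $V\le C$. Taking instead $m=\lceil2^dV\rceil$, the image is the whole torus. Consequently
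$$B\subset\mathbb B_C,\qquad N(v)\le C(|v|+\sigma)\quad\text{for all }v.$$

Let $r=\sqrt\sigma$ and $w=1_A*\rho_r$, where $\rho_r$ is a standard mollifier supported in $\mathbb B_r$. Then $\|w-1_A\|_1\le Cr$. Since $\int D^2\rho_r=0$,
$$\sup_{x+\mathbb B_r}|D^2w|\le W(x):=Cr^{-d-2}\int_{\mathbb B_{2r}}|1_A(x+v)-1_A(x)|\,dv,\qquad \int W\le \frac Cr.$$
For $y\in B$, Taylor's formula gives
$$1_{A+\sigma B}*\rho_r(x)\ge w(x-\sigma y)\ge w(x)-\sigma y\cdot\nabla w(x)-C\sigma^2W(x).$$
Maximize over $y$ and integrate. By (2.2) and the coarea formula,
$$\int_0^1P_K(\{w>t\})\,dt=\int h_K(-\nabla w)\le d+o(1).$$
So for some regular value $t\in[\sqrt r,1-\sqrt r]$, the set $E=\{w>t\}$ satisfies $P_K(E)\le d+o(1)$. It also satisfies $|E\triangle A|\le C\sqrt r$. Since $|K|\ge1$, (R3) gives both conclusions. ∎

For a line $L$ define, using one-dimensional measure,
$$m_X(L)=\min\{|X\cap L|,\ |\operatorname{co}(X\cap L)\setminus X|\}.$$

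**Lemma 2.3 (lines).** *For every direction $\theta$, we have $\int(m_A+m_B)\,dL\le C\varepsilon$, where the lines parallel to $\theta$ are parametrized by $\theta^\perp$.*

*Proof.* Let $L,L'$ be such lines, with $\alpha=|A\cap L|>0$ and $\beta=|B\cap L'|>0$. Let $\gamma$ be the length of $(1-\lambda)A+\lambda B$ on the line $(1-\lambda)L+\lambda L'$.

If $1/2\le\alpha/\beta\le2$, then (R1) gives $\gamma\ge(1-\lambda)\alpha+\lambda\beta+c\lambda(m_A(L)+m_B(L'))$. Otherwise (2.1) gives $\gamma\ge M_1(\alpha,\beta)\ge(1+c\lambda)M_0(\alpha,\beta)$. Since $m_A\le\alpha$ and $m_B\le\beta$, in both cases
$$\gamma\ge(\alpha+c\lambda m_A(L))^{1-\lambda}(\beta+c\,m_B(L'))^\lambda$$
for a smaller $c$. The Prékopa–Leindler inequality on $\theta^\perp$ yields
$$1+\lambda\varepsilon\ge\Big(1+c\lambda\int m_A\Big)^{1-\lambda}\Big(1+c\int m_B\Big)^\lambda.$$
Both integrals are at most $1$, so taking logarithms finishes the proof. ∎

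For small $\varepsilon$, Lemma 2.2 and John's theorem let us assume, with $R=R(d)\ge1$, that
$$\mathbb B_{1/R}\subset K\subset\mathbb B_R,\qquad |A\triangle K|+|K\setminus B|\ \text{ is as small as we wish}. \tag{2.3}$$

**Lemma 2.4.** *Fix $0<r<1$. If the quantity in (2.3) is small enough in terms of $r$, then*
$$|(1-r)K\setminus A|+|(1-r)K\setminus B|+|A\setminus(1+r)K|\le C_r\varepsilon.$$

*Proof.* Put $\rho=r/R$.

Let $X\in\{A,B\}$ and $x\in Z:=(1-r)K\setminus X$. Call a unit vector $\theta$ *suitable* for $x$ if both segments $[x,x\pm\rho\theta]$ meet $X$ in length at least $\rho/2$. Since $x+\mathbb B_\rho\subset K$, polar coordinates and (2.3) show that at least half of all directions are suitable.

Fix $\theta$ and a line $L$ parallel to it. The points of $Z\cap L$ for which $\theta$ is suitable lie in $\mathbb B_R\cap\operatorname{co}(X\cap L)\setminus X$. If there are any, then $|X\cap L|\ge\rho$. So they have total length at most $C_rm_X(L)$. Integrating over $L$ and $\theta$ and using Lemma 2.3 gives $|Z|\le C_r\varepsilon$.

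Next put $R_1=2R/(1-\bar\lambda)$ and let $x\in Z':=(A\cap\mathbb B_{R_1})\setminus(1+r)K$. Then $\operatorname{dist}(x,K)\ge\rho$. Now call $\theta$ suitable if $A$ meets $[x,x+\rho\theta]$ in length at most $\rho/2$, and $A\cap K$ meets the ray $x+\mathbb R_+\theta$ in length at least $1/(2R)$.

The rays that hit $\mathbb B_{1/(2R)}$ make up a fraction at least $c$ of all directions. By (2.3), at least half of them are suitable. A line through $x$ in a suitable direction has $m_A(L)\ge c_r$, and it meets $Z'$ in length at most $2R_1$. The same integration gives $|Z'|\le C_r\varepsilon$.

Finally, $\mathbb B_{R_1}\setminus\mathbb B_{2R}$ contains at least $c/\lambda$ disjoint open annuli of width $2R\sigma$. One of them meets $A$ in volume at most $C_r\lambda\varepsilon$. Let $A_1$ and $A_2$ be the parts of $A$ inside and outside this annulus. The sets $A_i+\sigma B$ overlap in a null set, and $|A_2|\le1/e$ by (2.3). By Brunn–Minkowski,
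$$1+\lambda\varepsilon\ge|A_1|^{1-\lambda}+|A_2|^{1-\lambda}\ge|A_1|+(1+\lambda)|A_2|\ge1-C_r\lambda\varepsilon+\lambda|A_2|.$$
Thus $|A\setminus\mathbb B_{R_1}|\le|A_2|\le C_r\varepsilon$. ∎

## 3. Proof of Theorem 2(a)

Assume (2.3) and choose $o\in B\cap\frac12K$. Let $P$ be a polytope with vertices in $B$, so close to $K$ that $o$ lies in its interior.

Lift $o$ to height $0$ and the vertices of $P$ to generic heights very close to $1$. The lower convex hull is the graph of a convex piecewise affine function. Its cells triangulate $P$ and refine the pyramids from $o$ over the facets. So each cell is a simplex with vertices in $B$, one of which is $o$.

Call $|B\cap S|/|S|$ the *density* of a simplex $S$. Discard the cells of density less than $2^{-d-1}$. For such a cell, $\frac12(o+S)\subset S\cap\frac34K$ contains volume at least $2^{-d-1}|S|$ outside $B$. By Lemma 2.4, the discarded cells have total volume at most $C\varepsilon$.

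Put $\kappa=1/(2d+2)$ and $\eta=2^{-d-1}\kappa$. Call a remaining simplex *stopped* if its density is less than $1-\eta$, and *active* otherwise.

In an active simplex, the points whose barycentric coordinates are all at least $\kappa$ fill a fraction $2^{-d}>\eta$ of the volume. So one of them lies in $B$. Join it to the facets. This gives $d+1$ children with vertices in $B$, relative volume at least $\kappa$, and density at least $1-\eta/\kappa\ge1/2$. Repeat with every active child.

**Stopped simplices.** Replace $B$ by $B\cap P$, and $A$ by a compact subset of the same volume. Then $\mathcal D\le\varepsilon':=\varepsilon+|K\setminus P|/\lambda$.

The children of a simplex are the cells of its gauge function about the chosen point. Hence Lemma 2.1, rescaled, applies at every step. It gives compact sets $A_S$ with $|A_S|=|B\cap S|$ and
$$\sum_{S\text{ stopped}}\mathcal D(A_S,B\cap S)\le\varepsilon'.$$
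A stopped simplex satisfies $\operatorname{co}(B\cap S)=S$ and $|S\setminus B|>\eta|S|$. By Lemma 2.2, rescaled, $\mathcal D(A_S,B\cap S)\ge c|B\cap S|\ge c|S|$. So the stopped simplices have total volume at most $C\varepsilon'$.

**Active simplices.** Starting from an active $S$, follow the chain of $d+1$ descendants that drops the original vertices one at a time. Each has volume at least $\kappa^{d+1}|S|$.

Suppose that none of them is stopped. Every vertex of the last one gives weight at least $\kappa$ to the first inserted point. So its barycentric coordinates in $S$ are all at least $\kappa^2$, and the last simplex has diameter at most $(1-\kappa^2)\operatorname{diam}S$.

Whether or not the chain stops, it follows that $\sum|S|\operatorname{diam}S$, taken over the active simplices of a generation, decreases by a factor $1-\kappa^{d+3}$ every $d+1$ generations. A simplex with a vertex in $B$ that contains $x$ has diameter at least $\operatorname{dist}(x,B)$. Since $B$ is closed, almost no point of $P\setminus B$ stays in active simplices forever.

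Therefore $|P\setminus B|\le C\varepsilon+C\varepsilon'$. Letting $P$ increase to $K$ proves (a). ∎

## 4. Proof of Theorem 2(b)

A set $X\subset[0,\infty)^d$ is *down-closed* if $x\in X$ and $0\le x'\le x$ coordinatewise imply $x'\in X$.

**Lemma 4.1.** *Compact down-closed sets of equal positive volume satisfy $|X\triangle Y|\le C\sqrt{|X|\,\mathcal D(X,Y)}$.*

*Proof.* Scale so that $|X|=1$. Let $T$ be the Knothe map [Kt] between the interiors of $X$ and $Y$. Thus $T_i$ depends only on $x_1,\dots,x_i$. As a function of $x_i$, it is the increasing rearrangement between the conditional laws of the $i$-th coordinates.

These laws have nonincreasing densities on intervals starting at $0$. Hence $T_i=\int_0^{x_i}t_i$, where $t_i=\partial_iT_i>0$, and $\prod_i t_i=1$ almost everywhere.

A triangular map whose $i$-th component is strictly increasing and locally absolutely continuous in $x_i$ is injective. By Fubini's theorem it satisfies the change of variables formula. Apply this to $(1-\lambda)x+\lambda T(x)$. By Jensen's inequality and (2.1),
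$$\lambda\mathcal D(X,Y)\ge\log\int_X\prod_i(1-\lambda+\lambda t_i)\ge\sum_i\int_X\log\frac{1-\lambda+\lambda t_i}{t_i^\lambda}\ge c\lambda\sum_i\int_X\psi(t_i).$$

Define another triangular map by $S_i(x)=\int_0^{x_i}\min\{1,t_i\}$. Then $S(x)\le x$ and $S(x)\le T(x)$ coordinatewise, so $S$ takes values in $X\cap Y$. Therefore
$$|X\cap Y|\ge\int_X\prod_i\min\{1,t_i\}\ge1-\sum_i\int_X\sqrt{\psi(t_i)}\ge1-C\sqrt{\mathcal D(X,Y)}.\qquad∎$$

Suppose that (b) fails. Then there is a sequence of triples $(A,B,\lambda)$, whose index we suppress, with $\inf_v|A\triangle(B+v)|>0$ and $\sqrt\varepsilon=o(\inf_v|A\triangle(B+v)|)$. In particular $\varepsilon\to0$. We may assume (2.3), with $|A\triangle K|\to0$, and that $K$ converges to a convex body $K_\infty$.

By Lemma 2.4, $A^0=A\cap2K$ omits only $O(\varepsilon)$ of $A$. Translate $A$ and $A^0$ by $o(1)$ so that $A^0$ and $B$ have the same barycenter. Lemma 2.4 still applies in this position.

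Put $\Delta=|A\triangle B|$. Then $\Delta\to0$ and $\sqrt\varepsilon=o(\Delta)$. By Lemma 2.4 the measures below are tight, so along a subsequence
$$\Delta^{-1}(1_A-1_B)\,dx\rightharpoonup\nu,\qquad \Delta^{-1}|1_A-1_B|\,dx\rightharpoonup\bar\nu.$$
Both limits are supported in $K_\infty$. The signed measure $\nu$ has zero mass and zero first moment.

**Step 1: $\nu=0$.** Fix a unit vector $\theta$. Let $\alpha,\beta$ be the densities of $x\cdot\theta$ on $A,B$, and let $Q_A,Q_B:(0,1)\to\mathbb R$ be the quantile functions. Put $a=\alpha\circ Q_A$ and $b=\beta\circ Q_B$. Then $Q_A'=1/a$ and $Q_B'=1/b$ almost everywhere.

Apply Brunn–Minkowski to the slices and substitute $(1-\lambda)Q_A+\lambda Q_B$. This gives
$$1+\lambda\varepsilon\ge\int_0^1a^{1-\lambda}b^\lambda\Big(\frac{1-\lambda}a+\frac\lambda b\Big),$$
so $\int_0^1\psi(a/b)\le C\varepsilon$ by (2.1).

Let $I$ be the interior of the projection of $K_\infty$ onto $\mathbb R\theta$, and let $\beta_\infty$ be the density of $x\cdot\theta$ on $K_\infty$. Both $Q_A$ and $Q_B$ converge locally uniformly to the quantile function of $\beta_\infty$.

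On a compact subinterval of $I$, Lemma 2.4 with small $r$ gives a constant $c_1>0$ such that $\alpha,\beta\ge c_1$ outside a set of length $O(\varepsilon)$. Hence, uniformly for $s$ in a compact subinterval of $(0,1)$,
$$Q_A(s)-Q_A(\tfrac12)=\int_{1/2}^s\frac{1}{\max\{a,c_1\}}+O(\varepsilon),$$
and likewise for $B$. The two integrands differ by at most $c_1^{-1}\sqrt{\psi(a/b)}$. So $Q_A-Q_B$ is constant up to $o(\Delta)$, locally uniformly.

The two distribution functions differ by at most $\Delta$, so $Q_A(\frac12)-Q_B(\frac12)=O(\Delta)$. Along a further subsequence, $(Q_A-Q_B)/\Delta$ therefore converges locally uniformly to a constant $\tau$.

The function $V(t)=\nu\{x\cdot\theta\le t\}$ vanishes outside $\bar I$. If $\chi'\in C_c^\infty(I)$, then
$$-\int\chi'V=\int\chi(x\cdot\theta)\,d\nu=\lim\int_0^1\frac{\chi(Q_A)-\chi(Q_B)}\Delta=\tau\int\chi'\beta_\infty.$$
Thus $V=-\tau\beta_\infty$ almost everywhere. Integrating gives $\tau=\int x\cdot\theta\,d\nu=0$. All one-dimensional marginals of $\nu$ vanish, so $\nu=0$. Consequently
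$$|A\cap W|-|B\cap W|=o(\Delta)\quad\text{for every polyhedron $W$ with }\bar\nu(\partial W)=0. \tag{4.1}$$

**Step 2: matching narrow cones.** Cover $\mathbb R^d$ by finitely many full-dimensional simplicial cones, each of angular diameter at most $1/(30R^2)$. Choose $o\in\mathbb B_{1/(10R)}$ such that $\bar\nu$ gives no mass to any facet hyperplane of these cones translated by $o$.

Fix one cone $\Gamma$, with unit generators $e_1,\dots,e_d$ and dual basis $l_1,\dots,l_d$. Choose $\tau_1,\dots,\tau_d$ successively so that the sets
$$W_i=\{x:l_j(x-o)\ge0\text{ for }j\le i\},\qquad W_i'=\{x:l_j(x-o)\ge\tau_j\text{ for }j\le i\}$$
satisfy $|A\cap W_i'|=|B\cap W_i|$.

We claim that every $\tau_i$ is $o(\Delta)$. Suppose this holds for all $j<i$. By Lemma 2.4, up to volume $O(\varepsilon)$ the set $A$ contains $\mathbb B_{1/(2R)}$ and lies in $\mathbb B_{2R}$. So, using (4.1),
$$|A\cap W'_{i-1}\cap\{l_i(x-o)\ge0\}|=|A\cap W_i|+o(\Delta)=|A\cap W_i'|+o(\Delta).$$
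The first and last volumes differ by at least $c\min\{1,|\tau_i|\}-C\varepsilon$. This proves the claim.

Thus $W_d'=o'+\Gamma$ with $|o'-o|=o(\Delta)$. The sets
$$X=(A-o')\cap\Gamma,\qquad Y=(B-o)\cap\Gamma$$
have equal volume. By the remark after Lemma 2.1, $\mathcal D(X,Y)\le\varepsilon$.

**Step 3: compression.** A line parallel to $e_i$ meets $\Gamma$ in a ray or not at all. Let $\mathcal C_i$ replace each nonempty fibre of a compact subset of $\Gamma$ by the initial segment of this ray of the same length.

This operation preserves compactness, volume, and down-closedness in the other coordinates. It does not increase symmetric differences. By the one-dimensional Brunn–Minkowski inequality, it does not increase $\mathcal D$. We claim that
$$|\mathcal C_iX\triangle X|+|\mathcal C_iY\triangle Y|\le C\varepsilon. \tag{4.2}$$

Let $L$ be parallel to $e_i$ and meet $(o'+\Gamma)\cap\mathbb B_{2R}$. Since $\Gamma$ is narrow, the point $x_L\in L$ nearest to $o'$ is within $1/(10R)$ of $o'$. The segment $\{x_L-te_i:0<t\le1/(10R)\}$ lies in $\frac12K$ and precedes the ray $L\cap(o'+\Gamma)$.

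If $A$ meets this segment, then the compressed fibre lies in $\operatorname{co}(A\cap L)$. So compression changes that fibre by at most $2m_A(L)$.

By Lemma 2.4, the lines on which $A$ misses the segment have measure $O(\varepsilon)$. These lines, together with those that miss $(o'+\Gamma)\cap\mathbb B_{2R}$, carry volume $O(\varepsilon)$ of $A\cap(o'+\Gamma)$. Lemma 2.3 now gives (4.2) for $X$. The proof for $Y$ is the same.

By (4.2) and the contraction property, $\mathcal C_d\cdots\mathcal C_1$ changes $X$ and $Y$ by $O(\varepsilon)$. The resulting sets are down-closed in the basis $(e_i)$. Lemma 4.1 gives $|X\triangle Y|\le C\sqrt\varepsilon=o(\Delta)$.

By part (a), $Y$ is within $O(\varepsilon)$ of a uniformly bounded convex set. So translating it by $o'-o$ changes it by $o(\Delta)$. Hence
$$|(B\cap(o+\Gamma))\setminus A|\le|(Y+o)\setminus(X+o')|=o(\Delta).$$
Summing over the cones gives $\Delta/2=|B\setminus A|=o(\Delta)$, a contradiction. ∎

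## 5. Proof of Theorem 1

Put $\varepsilon=\delta/\lambda$. We may assume that $\varepsilon$ is below a small constant, since otherwise $\ell=0$ works.

Approximate $f$ and $g$ from below with equal integrals, and renormalize all three functions by a common factor. At a cost $O(\delta)$ in $L^1$ and in the deficit, we may assume that $f$ and $g$ take finitely many positive values, each on a compact set of positive measure. Write $F_s=\{f\ge s\}$, $G_t=\{g\ge t\}$ and $H_u=\{h\ge u\}$.

### Step 1. Matching levels

For $0\le r\le1$ define $s(r)\le\max f$ and $t(r)\le\max g$ by
$$\int\min\{f,s(r)\}=\int\min\{g,t(r)\}=r.$$
These functions are increasing, convex and piecewise linear. We have $s'=1/a$ and $t'=1/b$, where $a=|F_{s(r)}|$ and $b=|G_{t(r)}|$.

Put $q=\min\{p,-1/(2n)\}$ and $u(r)=M_q(s(r),t(r))$. Define $D(r)$ by
$$|H_{u(r)}|\,u'(r)=1+\lambda D(r).$$
We claim that
$$\psi(s/t)+\psi(a/b)\le CD. \tag{5.1}$$

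Let $x=\log(t/s)$, $y=\log(b/a)$ and $N=1-1/q>n+1$. Since $H_u\supset(1-\lambda)F_s+\lambda G_t$, we have $|H_u|\ge M_{1/n}(a,b)$. Computing $u'$ gives
$$\log(1+\lambda D)\ge n\Phi(y/n)+\Phi((q-1)x-y)+(N-n-1)\Phi(0)-N\Phi(qx).$$
The weighted mean of the first three arguments is $\bar z=qx$. So the right side equals
$$n\beta(y/n)+\beta((q-1)x-y)+(N-n-1)\beta(0),$$
where $\beta(z)=\Phi(z)-\Phi(\bar z)-\Phi'(\bar z)(z-\bar z)\ge0$.

As $\Phi''\ge c\lambda$ on $[-1,1]$, we have $\beta(0)\ge c\lambda\min\{1,\bar z^2\}$. If $|\bar z|\le1/2$, we also have $\beta(y/n)\ge c\lambda\min\{1,(y/n-\bar z)^2\}$. This proves (5.1).

In particular $D\ge0$. Changing variables in $\int h\le1+\lambda\varepsilon$ gives
$$\int_0^1D\le\varepsilon,\qquad \int_0^{u(r)}|H_z|\,dz\le r+\lambda\varepsilon,\qquad \int_{u(1)}^\infty|H_z|\,dz\le\lambda\varepsilon. \tag{5.2}$$

Suppose that $s,t\le T$ and $s',t'\le T/|I|$ at the right endpoint of an interval $I$. By monotonicity and convexity these bounds hold on all of $I$. Then (5.1) gives
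$$\sup_I|s-t|\le\frac1{|I|}\int_I|s-t|+\int_I|s'-t'|\le CT\Big(\frac1{|I|}\int_ID\Big)^{1/2}. \tag{5.3}$$

### Step 2. Making the maxima comparable

Choose a point of differentiability $r_*\ge1-C\varepsilon$ at which $D$ is so small that $s/t$ and $a/b$ lie in $[1/2,2]$. In this paragraph all quantities are evaluated at $r_*$.

We have $|H_u|\le Cb$ and $tb\le r_*$. Apply (5.3) to $[r_*-tb,r_*]$ with $T=2t$. This gives $\psi(s/t)\le C\varepsilon/(tb)$. By (2.1),
$$\int_{M_q(s,t)}^{M_p(s,t)}|H_z|\,dz\le C\lambda\psi(s/t)\,tb\le C\lambda\varepsilon.$$
The functions $\min\{f,s\}$, $\min\{g,t\}$ and $\min\{h,M_p(s,t)\}$ satisfy the pointwise inequality in (1.1). Their integrals are $r_*$, $r_*$ and at most $r_*+C\lambda\varepsilon$.

Replace $f,g,h$ by these functions divided by $r_*$. This changes $f$ and $g$ by $O(\varepsilon)$ and multiplies $\varepsilon$ by a constant. After a mass-preserving dilation, we may therefore assume
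$$t(1)=\max g=1,\qquad 1/2\le s(1)\le2.$$
We use the notation of Step 1 for the new functions.

### Step 3. Geometric decay of the tails

For a large constant $\Lambda$ and $j\in\mathbb Z$, put
$$t_j=\Lambda^{-j},\qquad r_j=\int\min\{g,t_j\}.$$
Thus $r_j=1$ for $j\le0$, and $t(r_j)=t_j$ for $j\ge0$. We claim that
$$r_j/\Lambda\le r_{j+1}\le(1-c)r_j+C\varepsilon\qquad(j\ge0). \tag{5.4}$$
The first inequality is immediate.

Since $n+1/q<0$, there is a constant $L\ge2$ with $(1-\lambda)^nM_q(1,L)\ge1+c\lambda$. Indeed, the left side is at least $(1-\lambda)^{n+1/q}e^{-C\lambda L^q}$. Fix $\Lambda\ge2L$ so large that
$$(1+\Lambda^{-p})^n\le\Lambda/2. \tag{5.5}$$
This is possible because $p>-1/n$.

Call $r$ *balanced* if $1/2\le s(r)/t(r)\le2$. The point $1$ is balanced, and the unbalanced points have measure at most $C\varepsilon$. Choose a balanced $\bar r\in[r_j,r_j+C\varepsilon]$, and put $\bar s=s(\bar r)$ and $\bar t=t(\bar r)$.

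For $0<z\le\bar s$ let $U(z)=M_q(z,\min\{Lz,\bar t\})$. Then $U(\bar s)=u(\bar r)$ and $|H_{U(z)}|\ge(1-\lambda)^n|F_z|$. The quantity $(1-\lambda)^nU'(z)$ is at least $1+c\lambda$ for $z<\bar t/L$, and at least $1-C\lambda$ for $z>\bar t/L$.

Define $\rho$ by $s(\rho)=\bar t/L$. By (5.2),
$$\bar r+\lambda\varepsilon\ge(1+c\lambda)\rho+(1-C\lambda)(\bar r-\rho).$$
Hence $\rho\le(1-c)\bar r+C\varepsilon$. At a balanced point of $[\rho,\rho+C\varepsilon]$ we have $t\ge\bar t/(2L)\ge t_{j+1}$. So $r_{j+1}\le\rho+C\varepsilon$, which proves (5.4).

Let $C_0$ be a large constant, and let $J$ be the last index with $r_J\ge C_0\varepsilon$. We may assume $J\ge1$. The constants in the rest of this step and in Step 4 do not depend on $C_0$ once it is large.

By (5.4), $r_{j+1}\le(1-c)r_j$ for $0\le j\le J+2$. For $0\le j\le J$ define
$$\eta_j=\frac{\varepsilon}{r_j}\quad(j\le2),\qquad \eta_j=\frac1{r_j}\int_{r_{j+2}}^{r_{j-3}}D\quad(j\ge3).$$
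Then
$$\eta_j\le1/C_0,\qquad \sum_{j=0}^Jr_j\eta_j\le C\varepsilon. \tag{5.6}$$

For $1\le i\le J+2$, the interval $[r_i,r_{i-1}]$ has length $\asymp r_i$. Its middle third contains a point $\tilde r$ with $D(\tilde r)\le C/C_0$. There $s\le2t\le Ct_i$, and by convexity $s'\le2t'\le Ct_i/r_i$. Applying (5.3) to $[r_i,\tilde r]$ gives
$$|s(r_i)-t_i|\le Ct_i\Big(\frac1{r_i}\int_{r_i}^{r_{i-1}}D\Big)^{1/2}\le \frac{t_i}2. \tag{5.7}$$

### Step 4. Applying Theorem 2 to slabs

Let $\varphi(t)=t^p/p$, or $\varphi(t)=\log t$ if $p=0$. Then $\varphi$ is increasing and $\varphi(M_p(s,t))=(1-\lambda)\varphi(s)+\lambda\varphi(t)$. For $Z\subset\mathbb R^{n+1}$, write $Z[t]=\{x:(x,\varphi(t))\in Z\}$ for its slice at *level* $t$.

Fix $0\le j\le J$ and put $I_j=[r_{j+2},r_{j-2}]$. Define compact sets
$$A_j=\{(x,\varphi(z)):z\in s(I_j),\ x\in F_z\},\qquad B_j=\{(x,\varphi(z)):z\in t(I_j),\ x\in G_z\}.$$
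By (5.7) and Step 2, $s\asymp t\asymp t_j$ on $I_j$. Using (5.1),
$$|A_j|=\int_{I_j}s^{p-1},\qquad |B_j|=\int_{I_j}t^{p-1}\asymp t_j^{p-1}r_j,\qquad \big||A_j|-|B_j|\big|\le C\sqrt{\eta_j}\,|B_j|.$$

The slice of $(1-\lambda)A_j+\lambda B_j$ at level $z$ lies in $H_z$. It is empty unless $u(r_{j+2})\le z\le z^+$, where $z^+=M_p(s(r_{j-2}),t(r_{j-2}))$. Therefore
$$|(1-\lambda)A_j+\lambda B_j|\le\int_{I_j}u^{p-1}(1+\lambda D)+Ct_j^{p-1}\int_{u(r_{j-2})}^{z^+}|H_z|\,dz.$$

The last integral is at most $C\lambda\eta_jr_j$. For $j\le2$ this is (5.2). For $j\ge3$, (2.1) and (5.7) bound the length of the range by $C\lambda\eta_jt_j$, and (5.2) bounds the integrand by $Cr_j/t_j$.

By (2.1) and (5.1), we also have $u^{p-1}\le(1-\lambda)s^{p-1}+\lambda t^{p-1}+C\lambda t_j^{p-1}D$ on $I_j$. Using (2.1) once more,
$$|(1-\lambda)A_j+\lambda B_j|\le(1+C\lambda\eta_j)M_1(|A_j|,|B_j|)\le(1+C\lambda\eta_j)M_{1/(n+1)}(|A_j|,|B_j|).$$

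Rescaling both sets to unit volume changes the weight to $\lambda(1+O(\sqrt{\eta_j}))$. For large $C_0$, Theorem 2 applies with $d=n+1$ and with $(1+\bar\lambda)/2$ in place of $\bar\lambda$. A homothety of ratio $1+O(\sqrt{\eta_j})$ about a point of $\operatorname{co}B_j$ changes that set by relative volume $O(\sqrt{\eta_j})$. So, for some $(v_j,\tau_j)\in\mathbb R^n\times\mathbb R$,
$$|\operatorname{co}B_j\setminus B_j|\le C\eta_j|B_j|,\qquad |A_j\triangle(B_j+(v_j,\tau_j))|\le C\sqrt{\eta_j}\,|B_j|.$$

We can take $\tau_j=0$. Both sets have thickness at most $Ct_j^p$, and their slices shrink upwards. So a bottom layer of thickness $\theta$ holds at least a fraction $\min\{1,c\theta t_j^{-p}\}$ of the volume. The bottoms of $A_j$ and $B_j+(v_j,\tau_j)$ therefore differ in height by at most $C\sqrt{\eta_j}\,t_j^p$.

By (5.7), the same holds for the bottoms of $A_j$ and $B_j$. Hence $|\tau_j|\le C\sqrt{\eta_j}\,t_j^p$. Such a vertical shift changes $B_j$ by at most $2|\tau_j||G_{t_{j+2}}|\le C\sqrt{\eta_j}|B_j|$.

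Returning to the level variable, we obtain
$$\int_{t_{j+2}}^{t_{j-2}}|(\operatorname{co}B_j)[t]\setminus G_t|\,dt\le C\eta_jr_j, \tag{5.8}$$
$$\int_{t_{j+1}}^{t_{j-1}}|F_t\triangle(G_t+v_j)|\,dt\le C\sqrt{\eta_j}\,r_j. \tag{5.9}$$
In (5.9) we used that $A_j[t]=F_t$ and $B_j[t]=G_t$ on the range of integration, which follows from (5.7).

### Step 5. A single translation

For a convex body $P\subset\mathbb R^n$, let $\|\cdot\|_P$ be the norm with unit ball $P-P$. The longest chord of $P$ parallel to $v$ has length $l=|v|/\|v\|_P$. The projection of $P$ along $v$ has measure at most $n|P|/l$. Integrating over chords gives
$$\min\{1,\|v\|_P\}\,|P|\le|P\triangle(P+v)|\le2n\|v\|_P|P|. \tag{5.10}$$

Put $P_t=\operatorname{co}G_t$ and let $1\le j\le J$. By (5.8), and by (5.9) for $j-1$ and $j$,
$$\int_{t_j}^{t_{j-1}}|P_t\triangle(P_t+v_j-v_{j-1})|\,dt\le C(\sqrt{\eta_j}+\sqrt{\eta_{j-1}})\,r_j .$$
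Also $\int_{t_j}^{t_{j-1}}|P_t|\,dt\ge r_{j-1}-r_j\ge cr_j$. So for large $C_0$, which we now fix, (5.10) gives
$$\|v_j-v_{j-1}\|_{P_t}\le C(\sqrt{\eta_j}+\sqrt{\eta_{j-1}})$$
for some $t\ge t_j$. The sets $P_t$ are nested, so this holds for all $t\le t_j$.

Combining (5.8)–(5.10), for $0\le k\le J$,
$$\int_{t_{k+1}}^{t_k}|F_t\triangle(G_t+v_0)|\,dt\le Cr_k\sum_{j\le k}\sqrt{\eta_j}.$$
Sum over $k$, using the geometric decay of $r_k$, the Cauchy–Schwarz inequality and (5.6). Since $f$ and $g$ have equal integrals,
$$\tfrac12\|f(\cdot+v_0)-g\|_1=\int_0^1|(G_t+v_0)\setminus F_t|\,dt\le r_{J+1}+C\sum_{j\le J}r_j\sqrt{\eta_j}\le C\sqrt\varepsilon. \tag{5.11}$$

### Step 6. Gluing the convex hulls

**Lemma 5.1.** *Let $Q\subset Q'$ be compact convex sets, and let $P$ be compact and nonempty. Then*
$$|\{x:x+P\subset Q',\ x+P\not\subset Q\}|\le|Q'\setminus Q|.$$

*Proof.* Write $Q=\bigcap_iQ_i$, where $Q_0=Q'$ and $Q_i=Q_{i-1}\cap\{\xi_i\cdot x\le b_i\}$. Let $p_i$ maximize $\xi_i\cdot x$ on $P$. If $i$ is the first index with $x+P\not\subset Q_i$, then $x+p_i\in Q_{i-1}\setminus Q_i$. Sum over $i$. ∎

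For $\omega\in(1/\Lambda,1]$ put $z_j=\omega t_j$ and $n_j=|(\operatorname{co}B_j)[z_j]\setminus G_{z_j}|$. Averaging over $\omega$ and using (5.8) and (5.6), we can fix $\omega$ such that
$$\sum_{j=0}^Jt_jn_j\le C\varepsilon. \tag{5.12}$$
Let $E_j=\{(x,\varphi(t)):z_{j+1}\le t\le z_j,\ x\in G_t\}$. These sets are empty for $j\le-2$, and
$$E_{j-2}\cup E_{j-1}\cup E_j\subset B_j\qquad(0\le j\le J). \tag{5.13}$$

**Construction.** We build compact sets $X_1\subset\dots\subset X_J$, with hulls $K_j=\operatorname{co}X_j$. The lowest level of $X_j$ will be $z_j$. Start with $X_1=E_{-1}\cup E_0$.

Given $X_j$, let $P=K_j[z_{j-1}]$ and $Q=K_j[z_j]$. For $\xi\in\mathbb R^n$, let $l_\xi$ be the affine function with values $h_P(\xi)$ at $\varphi(z_{j-1})$ and $h_Q(\xi)$ at $\varphi(z_j)$. Define
$$Z_j=\{(x,\tau):\xi\cdot x\le l_\xi(\tau)\text{ for all }\xi\},\qquad Y_j=E_j\cap Z_j,\qquad X_{j+1}=X_j\cup Y_j.$$

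By induction, the slices of $X_j$ and $K_j$ grow as the level decreases from $1$ to $z_j$. Indeed, this property gives $P\subset Q$, so the slices of $Z_j$ also grow downwards. In particular $P$ and $Q$ are nonempty.

The set $Z_j$ is convex, and $Z_j[z_j]=Q$. The support function of the slices of $K_j$ is concave in the last coordinate. So $Z_j$ contains the part of $K_j$ at levels $\ge z_{j-1}$. Every segment from that part to $\operatorname{co}Y_j$ therefore crosses level $z_j$ inside $Q$. This has two consequences.

1. *$K_{j+1}$ and $K_j$ agree at levels $\ge z_{j-1}$.* A new point at such a level would lie on one of these segments, before it crosses $Q$.
2. *$K_{j+1}[z_j]\subset\operatorname{co}(E_{j-1}\cup E_j)[z_j]$.* This slice is the convex hull of the points where segments with endpoints in $X_{j+1}$ meet level $z_j$. If one endpoint has level $\ge z_{j-1}$, the meeting point lies in $Q\subset\operatorname{co}G_{z_j}$. Otherwise both endpoints lie in $E_{j-1}\cup E_j$.

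Property 2 also holds trivially for $j=0$.

Let $K=K_J$. For $-1\le j\le J-1$, the part of $K$ between levels $z_{j+1}$ and $z_j$ is the hull of its two boundary slices and the points of $X_J$ between them. By properties 1 and 2 and (5.13), it lies in $\operatorname{co}B_{j+1}$. So (5.8) and (5.6) give
$$\int_{z_J}^1|K[t]\setminus G_t|\,dt\le C\varepsilon. \tag{5.14}$$

**The discarded part.** For $1\le j<J$ let $e_j=\sup_{z_{j+1}\le t\le z_j}|G_t\setminus Y_j[t]|$, and put $e_0=0$. For $t$ in this range, define $\theta$ by
$$\varphi(z_j)=(1-\theta)\varphi(z_{j-1})+\theta\varphi(t).$$
Then $1\le1/\theta\le1+\Lambda^{-p}$. A point $x\in G_t$ belongs to $Y_j[t]$ exactly when $\theta x+(1-\theta)P\subset Q$.

By property 2 for $j-1$ and (5.13), every $x\in G_t$ satisfies $\theta x+(1-\theta)P\subset Q':=(\operatorname{co}B_j)[z_j]$. Moreover $|Q'\setminus Q|\le n_j+e_{j-1}$. Lemma 5.1 and (5.5) yield
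$$e_j\le(1+\Lambda^{-p})^n(n_j+e_{j-1})\le\tfrac\Lambda2(n_j+e_{j-1}).$$
Multiply by $t_j$, sum, and use (5.12):
$$\int_{z_J}^1|G_t\setminus K[t]|\,dt\le\sum_jt_je_j\le C\varepsilon. \tag{5.15}$$

Define $\ell(x)=\max\{t:x\in K[t]\}$ for $x\in K[z_J]$, and $\ell=0$ elsewhere. Since $K$ is convex, $\ell$ is $p$-concave. Its superlevel sets are $K[t]$ for $t\ge z_J$, and $K[z_J]$ for $0<t\le z_J$.

The levels below $z_J$ contribute at most $r_J+z_J(|G_{z_J}|+n_J)\le C\varepsilon$ to $\|g-\ell\|_1$, because $r_J\le\Lambda C_0\varepsilon$. With (5.14) and (5.15) we obtain
$$\|g-\ell\|_1\le C\varepsilon.$$
By (5.11), also $\|f(\cdot+v_0)-\ell\|_1\le C\sqrt\varepsilon$. After undoing the dilation, both estimates hold for the original functions, since the other reductions cost only $O(\varepsilon)$.

### Step 7. The function $h$

Return to the original triple, and translate $f$ and $h$ so that $v_0=0$. Since $\ell$ is $p$-concave, the functions $\min\{f,\ell\}$, $\min\{g,\ell\}$ and $\min\{h,\ell\}$ satisfy the pointwise inequality in (1.1). The Borell–Brascamp–Lieb inequality gives $\int\min\{h,\ell\}\ge1-C\sqrt\varepsilon$. Therefore
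$$\|h-\ell\|_1=\int h+\int\ell-2\int\min\{h,\ell\}\le C\sqrt\varepsilon.$$
This completes the proof of Theorem 1. ∎
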